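# Existence and rigidity of SRB measures for smooth generic flows

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Morales [Mo] extended a theorem of Araujo [A] to three-dimensional flows with singularities (see also [ARS]). For a $C^1$ generic such flow with finitely many sinks, Lebesgue almost every orbit tends to one of finitely many hyperbolic or singular-hyperbolic attractors. This is a case of the program of Palis [P], who asks that typical systems, in every dimension and every smooth topology, have attractors whose SRB measures describe almost every orbit.

The argument of [Mo] rests on $C^1$ perturbation lemmas and on the hyperbolicity of the attractors. Neither is available for smooth flows in higher dimension. What remains is the construction of Pesin and Sinai [PS]: an attracting set with a strong unstable bundle carries Gibbs $u$-states, and these account for the statistics of almost every orbit in its basin. But a Gibbs $u$-state is smooth only along the strong unstable direction, and it need not be an SRB measure. It is therefore natural to ask whether the two notions agree for typical smooth systems.

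In this paper we prove that they do for $C^\infty$ generic flows and diffeomorphisms. We make no assumption on the dimension, the singularities or the center direction. We do not even assume partial hyperbolicity.

The question was studied numerically on $\mathbb T^3$ in [GMK]. Rigidity theorems for one-dimensional expanding centers were proved by Katz [Ka], by Alvarez, Leguil, Obata and Santiago [ALOS], and by Eskin, Potrie and Zhang [EPZ]; see also [ACW]. In general dimension, Brown, Eskin, Filip and Rodriguez Hertz [BEFR] obtain additional invariance from a quantitative non-integrability hypothesis. SRB measures are known to exist on partially hyperbolic attractors whose center splits into one-dimensional bundles [CMY], [B2], and on mostly contracting or mostly expanding ones [BDV]. The rigidity results above concern an individual system satisfying a geometric hypothesis. Ours is a generic statement, and its proof is different.

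Let $M$ be a closed Riemannian manifold of dimension $d$, and let $\mathfrak X^\infty(M)$ be the space of $C^\infty$ vector fields with the $C^\infty$ topology. We write $X_t$ for the flow of $X$. A property holds for a *$C^\infty$ generic flow* if it holds on a residual subset of $\mathfrak X^\infty(M)$.

For an invariant probability $\mu$, let $h_X(\mu)$ be the entropy of $X_1$, and let $\chi^+_X(\mu)$ be the integrated sum of the positive Lyapunov exponents. For a linear map $A$, put $|A|_*=\max_{0\le j\le d}\|\wedge^jA\|\ge1$. Then
$$\chi^+_X(\mu)=\inf_{n\ge1}\frac1n\int\log|DX_n|_*\,d\mu. \tag{1}$$
In particular, $\chi^+_X(\mu)$ is upper semicontinuous in $(X,\mu)$.

Suppose that $\mu$ is ergodic, with distinct exponents $\chi_1>\chi_2>\cdots$. If $\chi_i>0$, almost every $x$ has a *strong unstable manifold*
$$W^i(x)=\Big\{y:\limsup_{t\to\infty}\tfrac1t\log d(X_{-t}y,X_{-t}x)\le-\chi_i\Big\}.$$
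Following [BEFR], we call $\mu$ a *generalized $u$-Gibbs state* if its conditional measures on the manifolds $W^i$ are absolutely continuous for some $i$ with $\chi_i>0$. It is an *SRB measure* if this holds for the smallest positive exponent. A non-ergodic measure is SRB if almost all its ergodic components are. By Ledrappier and Young [LY], an ergodic measure with a positive exponent is SRB if and only if $h_X(\mu)=\chi_X^+(\mu)$.

Our main result is the following.

**Theorem A.** *Every generalized $u$-Gibbs state of a $C^\infty$ generic flow is an SRB measure. The same holds for $C^\infty$ generic diffeomorphisms.*

Genericity is needed. Let $f$ and $g$ be linear Anosov maps of $\mathbb T^2$, with $f$ expanding more strongly. The product of Lebesgue measure and the Dirac mass at the origin is a generalized $u$-Gibbs state of $f\times g$, and it is not SRB.

An *attracting set* is a set $A=\bigcap_{t\geq0}X_t(U)$, where $U$ is open and $X_t(\overline U)\subset U$ for $t>0$. A *strong unstable bundle* over $A$ is a nontrivial uniformly expanded bundle $E^{uu}$ that is part of a dominated splitting $T_AM=E^{uu}\oplus E^{cs}$. A *Gibbs $u$-state* is an invariant probability on $A$ with absolutely continuous conditional measures on the leaves tangent to $E^{uu}$.

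**Corollary 1.1.** *Let $A$ be an attracting set with a strong unstable bundle, for a $C^\infty$ generic flow or diffeomorphism. Then $A$ carries an SRB measure, and every Gibbs $u$-state on $A$ is SRB. Moreover, for Lebesgue almost every point in the basin of $A$, every accumulation point of its time averages is an SRB measure.*

**Corollary 1.2.** *Let $A$ be a transitive hyperbolic attractor of a $C^\infty$ generic flow or diffeomorphism, and let $E^{uu}$ be any strong unstable bundle over $A$. Then the SRB measure of $A$ is its only Gibbs $u$-state. In every strong unstable leaf, Lebesgue almost every point is equidistributed for this measure, and so has a dense orbit in $A$.*

These results fall short of Palis' conjecture. We do not prove that the SRB measures are physical or finite in number, since they may have additional zero exponents. Nor do we remove the alternative of infinitely many sinks from [Mo].

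Theorem A will be deduced from a perturbation theorem, whose statement needs some definitions.

A *type* is a tuple $\theta=(k,a,b,\varepsilon,N)$. Here $k,N$ are positive integers, and $a,b,\varepsilon$ are rationals with $0<a<b$ and $0<\varepsilon<10^{-3}\min(a,b-a)$. Let $\|Y\|_{C^3}<N$. The *Pesin block* $K_\theta(Y)$ is the set of points $x$ with $|Y(x)|\ge1/N$ that admit a splitting $T_xM=F\oplus E$, with $\dim F=k$, such that
$$\|DY_{-m}|F_j\|\le Ne^{\varepsilon|j|-bm},\qquad \|DY_m|E_j\|\le Ne^{\varepsilon|j|+am},\qquad \angle(F_j,E_j)\ge N^{-1}e^{-\varepsilon|j|}$$
for all $j\in\mathbb Z$ and $m\ge0$. Here $F_j=DY_j(F)$ and $E_j=DY_j(E)$.

Through each $x\in K_\theta(Y)$ passes a local strong unstable disc $W'(x)$, tangent to $F$, whose size depends only on $\theta$ (see Lemma 2.2).

**Definition 1.3.** A $Y$-invariant probability $\nu$ is *$(\theta,H,\beta)$-smooth* if there are a measure $\nu'\le\nu$ of mass at least $1-\beta$ and a probability $\pi$, both carried by $K_\theta(Y)$, such that
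$$\nu'\le H\int \mathrm{Leb}_{W'(x)}\,d\pi(x).$$

**Theorem B.** *Let $X\in\mathfrak X^\infty(M)$, and let $\varphi$ be a continuous function with $h_X(m)\le\int\varphi\,dm$ for every $X_1$-invariant probability $m$. There is $C_*>0$ with the following property. Take any type $\theta$ with $N>\|X\|_{C^3}$ and any $H,\beta,\delta>0$. Then every $C^\infty$ neighborhood of $X$ contains a field $Y$ such that*
$$\chi_Y^+(\nu)\le\int\varphi\,d\nu+6\delta+C_*\beta$$
*for every $(\theta,H,\beta)$-smooth measure $\nu$ of $Y$.*

The idea is as follows. By Yomdin's theory, the points that violate a finite-time form of the entropy formula have exponentially small volume. We add a small random vector field to $X$, chosen independently on many small cells. An expanded unstable disc crosses many cells, so its points receive independent displacements, and most of them miss the small set. The failure probability is low enough that one realization works for all unstable discs at once.

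The use of noise to obtain the entropy formula comes from Cowieson and Young [CY] and from [CMY]. There the noise is renewed at every step, whereas here it is frozen into a single flow. The volume estimate follows Kozlovski [Ko] and Burguet [B1]. The passage to generic flows is the usual semicontinuity argument, which is also used in [Mo].

## 2. Proof of Theorem B

Fix $X,\varphi,\theta,H,\beta,\delta$ as in the statement. For a field $Y$ and an integer $n$, write $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ Y_j$ and
$$B_n(Y)=\{x:\log|DY_n(x)|_*>S_n\varphi(x)+4\delta n\}.$$

We begin with the volume estimate.

**Lemma 2.1.** *There are $C>0$ and a neighborhood $\mathcal V$ of $X$ such that $\mathrm{Leb}(B_n(Y))\le Ce^{-\delta n}$ for all $Y\in\mathcal V$ and $n\ge1$.*

*Proof.* Fix a finite atlas. Yomdin's local volume estimate [Y] (see also [G], [N]) gives $\varepsilon_0,C>0$ and a $C^\infty$ neighborhood of $X$ with the following property. Let $Y$ be in this neighborhood, let $B$ be a Bowen ball of $Y_1$ of length $n$ and radius $\varepsilon_0$, and let $\sigma$ be a coordinate $j$-plane of a chart. Then the $j$-volume of $Y_n(\sigma\cap B)$ is at most $Ce^{\delta n}$. The constants are uniform because they depend only on bounds for finitely many derivatives of $Y_1$.

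The norm $\|\wedge^jDY_n\|$ is at most a constant times the sum of the Jacobians along the coordinate $j$-planes. Hence Fubini's theorem gives
$$\int_B|DY_n|_*\,d\mathrm{Leb}\le Ce^{\delta n}. \tag{2}$$
We may assume that $\varphi$ oscillates by less than $\delta$ on balls of radius $\varepsilon_0$.

By the variational principle, $-\varphi$ has nonpositive pressure for $X_1$. So there are $m\ge1$ and a finite set $Z$ such that the sets
$$A_z=\{x:d(X_ix,X_iz)<\varepsilon_0/4\text{ for }0\le i<m\},\qquad z\in Z,$$
cover $M$, and
$$\sum_{z\in Z}\exp\Big(-\sum_{i<m}\varphi(X_iz)\Big)\le e^{\delta m}.$$
For $Y$ close to $X$ we have $d(Y_ix,X_iz)<\varepsilon_0/2$ whenever $x\in A_z$ and $0\le i<m$.

Consider the sets $A_{z_0}\cap Y_{-m}A_{z_1}\cap Y_{-2m}A_{z_2}\cap\cdots$, with $\lceil n/m\rceil$ factors. They cover $M$, and each lies in a Bowen ball as above. The suprema of $e^{-S_n\varphi}$ over them add up to at most $Ce^{2\delta n}$. Together with (2), this gives
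$$\int|DY_n|_*\,e^{-S_n\varphi}\,d\mathrm{Leb}\le Ce^{3\delta n}.$$
Markov's inequality concludes the proof. ∎

Next we collect what we need from Pesin theory. Put $\lambda=(a+b)/2$.

**Lemma 2.2.** *There are positive constants $r_0,c_0,c,C,\tau'$, depending only on $\theta$, with the following properties. For $\|Y\|_{C^3}<N$ and $x\in K_\theta(Y)$ there is a smooth disc $W(x)=\exp_x(\operatorname{graph}h_x)$. Here $h_x$ maps the ball of radius $r_0$ in $F$ to $E$, with $h_x(0)=0$, $Dh_x(0)=0$ and $\|h_x\|_{C^2}\le C$. Moreover:*

*(a) The set of pairs $(Y,x)$ with $x\in K_\theta(Y)$ is closed in $\{\|Y\|_{C^3}<N\}\times M$. The disc $W(x)$ depends continuously on the pair in the $C^1$ topology.*

*(b) For $y,z\in W(x)$ and $t\ge0$, we have $d(Y_{-t}y,Y_{-t}z)\le Ce^{-\lambda t}d(y,z)$. The Jacobians of $Y_{-t}|W(x)$ at $y$ and $z$ have ratio at most $C$.*

*(c) $W(x)$ contains every $y$ such that $d(Y_{-m}y,Y_{-m}x)\le c_0e^{-\lambda m}$ for all integers $m\ge0$.*

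*(d) For $z,z'\in W(x)$ and $|t|\le\tau'$, we have $d(Y_tz,z')\ge c\,d(z,z')$.*

*(e) Suppose that $0<\rho\le1$ and $\|D^jY\|\le A_j\rho^{1-j}$ for all $j\ge1$. Then $\|D^jh_x\|\le A_j'\rho^{1-j}$ for all $j\geq1$, where the $A'_j$ depend only on $\theta$ and the $A_j$.*

*Proof.* Items (a)–(c) are the local strong unstable manifold theorem for $Y_1$; see [BP] and [LY, Part II].

The forward iterates of the vector $Y(x)$ are bounded, so $Y(x)\in E$. Its length and its angle with $F$ are at least $1/N$. Therefore $(z,t)\mapsto Y_tz$ is uniformly bi-Lipschitz on $W(x)\times[-\tau',\tau']$ when $r_0$ and $\tau'$ are small. This gives (d).

For (e), the map $Y_1$ satisfies bounds of the same form as $Y$. These bounds persist in the Lyapunov charts along the backward orbit of $x$, once each chart is rescaled by its distortion constant $\ell$. Indeed, a derivative of order $j\ge2$ gains a factor $\ell$ from the change of norm and a factor $\ell^{1-j}$ from the rescaling.

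Let $\widetilde h$ be the graph transform of a function $h$. Differentiate $j\ge2$ times, and assume the bounds on the lower derivatives. We get
$$\|D^j\widetilde h\|\le\vartheta\|D^jh\|+C_j\rho^{1-j},$$
where $\vartheta<1$ because $F$ is expanded and dominates $E$ in the charts. Iterating from the zero graph and passing to the limit proves (e) by induction on $j$. ∎

Choose $r_1=r_1(\theta)<r_0/2$ so small that the part of $W(x)$ over the ball of radius $2r_1$ satisfies the inequality in (c) with $c_0/4$ in place of $c_0$. The disc $W'(x)$ of Definition 1.3 is the part of $W(x)$ over the ball of radius $r_1$.

We now define the perturbation. Shrink $\mathcal V$ so that it lies in the prescribed neighborhood of $X$, and so that $\|Y\|_{C^3}<N$ and $\|Y-X\|_{C^1}<1$ on $\mathcal V$. Choose $r\ge4$ such that $\mathcal V$ contains every field sufficiently $C^r$-close to $X$. Choose $\tau\in(0,1)$ such that
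$$d(Y_tz,z)\ge\tfrac12|t|\,|Y(z)|\qquad(Y\in\mathcal V,\ z\in M,\ |t|\le2\tau). \tag{3}$$
This is possible because the fields are uniformly Lipschitz.

Let $\rho>0$ be small, and put
$$\eta=\rho^{r+1},\qquad n=\Big\lceil\frac{d(r+2)+2}{\delta}\log\frac1\rho\Big\rceil,\qquad T=\Big\lceil\frac3\lambda\log\frac1\rho\Big\rceil,\qquad L=T+n+1 .$$
From now on, the constants $c,C$ are independent of $\rho$ and of the random choices. All estimates are asserted for sufficiently small $\rho$.

Take a maximal $\rho$-separated set $\mathcal A\subset M$. For $w\in\mathcal A$, call the closed ball $Q_w=\overline B(w,3\rho)$ a *cell*. Put $\psi_w(z)=\psi(d(z,w)/\rho)$, where $\psi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

Let $\xi_w$, $w\in\mathcal A$, be independent random vectors, each uniform in the unit ball of $T_wM$. Regard $\xi_w$ as a constant field in normal coordinates at $w$, and define
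$$Y=X+\eta\sum_{w\in\mathcal A}\psi_w\xi_w .$$
The cells have bounded overlap, so $\|D^j(Y-X)\|\le C_j\eta\rho^{-j}$. Thus every realization belongs to $\mathcal V$ and satisfies the hypothesis of Lemma 2.2(e).

Call a point $x$ *exceptional* if $z=Y_Tx$ satisfies the following conditions:

1. $|X(z)|\ge 1/(2N)$;
2. $d(Y_tz,z)>5\rho$ for $t\in[-T,-\tau]\cup[\tau,\tau+n]$;
3. $Y_\tau z\in B_n(Y)$.

Call a tuple $(x_1,\dots,x_p)$ *separated* if $d(Y_Tx_j,\,Y_{[0,L]}x_i)>5\rho$ whenever $i<j$.

**Lemma 2.3.** *For fixed points $x_1,\dots,x_p$, the probability that they are all exceptional and form a separated tuple is at most $\rho^p$.*

*Proof.* Fix $j$. Reveal the arcs $Y_{[0,L]}x_i$ for $i<j$, the arc $Y_{[0,T-\tau]}x_j$, and the variables $\xi_w$ of all the cells meeting these arcs. The arcs depend only on the revealed variables. So, conditionally on this information, the remaining variables are still independent and uniform.

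The information also determines whether $x_1,\dots,x_{j-1}$ are exceptional and separated. It therefore suffices to bound by $\rho$ the conditional probability that $x_j$ is exceptional and separated from the earlier points.

Put $y=Y_{T-\tau}x_j$ and $z=Y_Tx_j$. Let $w\in\mathcal A$ be a point nearest to $X_\tau y$, chosen by a fixed rule. Both $y$ and $w$ are determined by the revealed information. Since $d(z,X_\tau y)\le C\eta$, we have $Q_w\subset B(z,5\rho)$.

Let $Y^w$ be the field obtained from $Y$ by setting $\xi_w=0$. On the event under consideration, three things hold:

- $|X(y)|\ge c$, by condition 1.
- The variable $\xi_w$ has not been revealed, by separation and condition 2.
- $Y_{2\tau}y\in B_n(Y^w)$. Indeed, by condition 2 the orbit of $Y_{2\tau}y$ avoids $Q_w$ for time $n$, so condition 3 is unchanged when $Y$ is replaced by $Y^w$.

Assume the first two properties, and fix all the variables except $\xi_w$. Then $y$ and $Y^w$ are fixed. Consider the map $\Phi(\xi_w)=Y_{2\tau}y$. The variational equation gives
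$$D\Phi\cdot v=\eta\int_0^{2\tau}\psi_w(Y_ty)\,DY_{2\tau-t}(Y_ty)\,v\,dt .$$
By (3), the integrand vanishes unless $|t-\tau|\le C\rho$. Also, the orbit stays within $C\eta$ of the $X$-orbit of $y$. Hence, uniformly in $\xi_w$,
$$D\Phi=\eta\kappa\,\big(DX_\tau(w)+o(1)\big),\qquad \kappa=\int_0^{2\tau}\psi_w(X_ty)\,dt\in[c\rho,C\rho].$$
Thus $\Phi$ is injective, and the law of $Y_{2\tau}y$ has density at most $C(\eta\rho)^{-d}$. By Lemma 2.1, the third property has probability at most
$$C(\eta\rho)^{-d}e^{-\delta n}\le C\rho^2\le\rho .$$
This proves the lemma. ∎

To pass from fixed points to all unstable discs, we approximate the discs by a finite family.

The fields in $\mathcal V$ are $C^2$-bounded, $L=O(\log(1/\rho))$, and $|\cdot|_*\ge1$. So there is an integer $q$, independent of $\rho$, such that $d(x,x')\le\rho^{q-1}$ implies
$$
\begin{aligned}
&d(Y_tx,Y_tx')\le\rho^2\quad(0\le t\le L),\\
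&\big|\log|DY_n(Y_{T+\tau}x)|_*-\log|DY_n(Y_{T+\tau}x')|_*\big|\le1 .
\end{aligned} \tag{4}
$$

A *patch* of a realization $Y$ is a map $\sigma:[0,1]^k\to W(x)$, with $x\in K_\theta(Y)$, of the form
$$\sigma(u)=\exp_x\big(v+h_x(v)\big),\qquad v=v_0+\rho^2u .$$
Here we use orthonormal coordinates on $F$, and we require the cube $v_0+[0,\rho^2]^k$ to meet the ball of radius $r_1$.

Embed $M$ in a Euclidean space. By Lemma 2.2(e), $\|D^q\sigma\|\le C\rho^{q+1}$, and the lower derivatives of $\sigma$ are bounded. So $\sigma$ is within $C\rho^{q+1}$ of a polynomial of degree less than $q$ with bounded coefficients.

Discretize the coefficients at scale $\rho^q$, and choose one patch from each class that occurs for some realization. We obtain a nonrandom family $\mathcal T$ of maps $[0,1]^k\to M$ with two properties:

- $\#\mathcal T\le\rho^{-K}$, for a constant $K$.
- Every patch of every realization is uniformly $\rho^{q-1}$-close to a member of $\mathcal T$.

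Fix an integer $p>2K$. For $P\in\mathcal T$, let $\Omega_P\subset([0,1]^k)^p$ consist of the tuples $(u_1,\dots,u_p)$ for which the points $P(u_i)$ are exceptional and separated. By Lemma 2.3 and Fubini's theorem, the expected measure of $\Omega_P$ is at most $\rho^p$. By Markov's inequality, the probability that some $\Omega_P$ has measure at least $\rho^{p/2}$ is at most $\rho^{p/2-K}<1$.

We may therefore **fix a realization $Y$** such that
$$\mathrm{Leb}(\Omega_P)<\rho^{p/2}\qquad\text{for every }P\in\mathcal T. \tag{5}$$
The rest of the proof is deterministic.

Let $G$ be the set of points $x$ such that $z=Y_Tx$ belongs to $K_\theta(Y)$ and satisfies
$$d(Y_tz,z)>6\rho\quad(\tau\le|t|\le L),\qquad \log|DY_n(Y_\tau z)|_*>S_n\varphi(Y_\tau z)+5\delta n .$$

**Lemma 2.4.** *For every $x\in K_\theta(Y)$ we have $\mathrm{Leb}_{W'(x)}(G)\le C\rho^{1/3}$.*

*Proof.* The disc $W'(x)$ is covered by $C\rho^{-2k}$ patches, each with Jacobian comparable to $\rho^{2k}$. So it suffices to prove that $S=\sigma^{-1}(G)$ has measure less than $\rho^{1/3}$ for every such patch $\sigma$.

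We first claim that, for every orbit arc $Z$ of duration $L$,
$$\mathrm{Leb}\{u\in S:\ d(Y_T\sigma(u),Z)\le6\rho\}\le CL\rho. \tag{6}$$

The set $Y_T\sigma(S)$ lies in $K_\theta(Y)$. Choose a maximal family of points $y_j$ in it whose discs $W'(y_j)$ are pairwise disjoint. For any $y\in Y_T\sigma(S)$, the disc $W'(y)$ meets some $W'(y_j)$. Then $y\in W(y_j)$, by Lemma 2.2(c) and the choice of $r_1$.

By Lemma 2.2(b), each set $Y_{-T}W(y_j)$ has diameter at most $Ce^{-\lambda T}\le\rho^2$, and it meets the patch. By (b) and (c), it lies in $W(x)$. The discs $Y_{-T}W'(y_j)$ are disjoint, so they are countably many and
$$\sum_j\mathrm{vol}\big(Y_{-T}W'(y_j)\big)\le C\rho^{2k}. \tag{7}$$

Cut $Z$ into at most $CL$ arcs of duration at most $\tau'$. If $z,z'\in W(y_j)$ are within $6\rho$ of one of these arcs, then $d(Y_tz,z')\le C\rho$ for some $|t|\le\tau'$. By (d), $d(z,z')\le C\rho$. Thus the part of $W(y_j)$ within $6\rho$ of $Z$ has volume at most $CL\rho$.

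By the distortion bound in (b), the image of this part under $Y_{-T}$ has volume at most $CL\rho\cdot\mathrm{vol}(Y_{-T}W'(y_j))$. Summing over $j$ with (7), and dividing by the Jacobian of $\sigma$, proves (6).

Now take $P\in\mathcal T$ that is $\rho^{q-1}$-close to $\sigma$. By (4) and the uniform continuity of $\varphi$, the point $P(u)$ is exceptional for every $u\in S$.

Suppose that $\mathrm{Leb}(S)\ge\rho^{1/3}$, and choose $u_1,\dots,u_p\in S$ one after another. At the $j$-th step, apply (6) to the arcs $Y_{[0,L]}P(u_i)$ with $i<j$. By (4), separation excludes a set of values of $u_j$ of measure at most $CpL\rho\le\rho^{1/3}/2$. Therefore
$$\mathrm{Leb}(\Omega_P)\ge(\rho^{1/3}/2)^p>\rho^{p/2},$$
which contradicts (5). ∎

It remains to discard the points that return too early.

**Lemma 2.5.** *There is $C_0$, depending only on $d$, such that every $(\theta,H,\beta)$-smooth measure $\nu$ of $Y$ satisfies*
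$$\nu\{z\in K_\theta(Y):\ d(Y_tz,z)\le6\rho\text{ for some }\tau\le|t|\le L\}\le C_0\beta+CL\rho .$$

*Proof.* We treat negative times first. Let
$$R=\{z:\ d(Y_{-t}z,z)\le24\rho\text{ for some }t\in[\tau,L+1]\}.$$

Fix a large constant $T_0$, and put $m=\lceil T_0/\tau\rceil$. If $d(Y_{-t}z,z)\le24\rho$ with $t\in[\tau,T_0]$, then $d(Y_{-mt}z,z)\le C\rho$ and $mt\in[T_0,mT_0]$. So every $z\in R$ satisfies $d(Y_{-t}z,z)\le C\rho$ for some $t\in[T_0,L+1]$.

Cut this time interval into at most $CL$ intervals of length at most $\tau'$. Suppose that $z,z'\in W(x)$ have such times $t,t'$ in the same interval. By Lemma 2.2(b),
$$d(Y_{t-t'}z,z')\le C\rho+C'e^{-\lambda T_0}d(z,z'),$$
where $C'$ does not depend on $T_0$. If $T_0$ is large, (d) gives $d(z,z')\le C\rho$. Hence $\mathrm{Leb}_{W(x)}(R)\le CL\rho$ for every $x\in K_\theta(Y)$. Definition 1.3 then yields
$$\nu(R)\le\beta+CHL\rho. \tag{8}$$

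We reduce positive times to (8). For $w\in\mathcal A$ with $|Y(w)|\ge1/(2N)$, let $D_w$ be the disc of radius $8\rho$ centered at $w$ and normal to $Y(w)$. Consider the flow box
$$U_w=\{Y_tv:\ v\in D_w,\ |t|\le8\rho/|Y(w)|\}.$$
It satisfies $B(w,7\rho)\subset U_w\subset B(w,12\rho)$. On $U_w$, the measure $\nu$ is the product of $dt$ and a transverse measure on $D_w$. The first return map to $D_w$ is injective and preserves the transverse measure. By (3), its return times are at least $\tau$.

Let $D_w^+$ be the set of points of $D_w$ with first return time at most $L+1$, and let $D_w^-$ be its image under the return map. The parts $U_w^\pm$ of $U_w$ over $D_w^\pm$ have the same $\nu$-measure, and $U_w^-\subset R$.

Suppose that $z\in K_\theta(Y)$ and $d(Y_tz,z)\le6\rho$ for some $t\in[\tau,L]$. Then $z\in U_w^+$ for a point $w\in\mathcal A$ nearest to $z$. So the set of all such $z$ has measure at most
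$$\sum_w\nu(U_w^+)=\sum_w\nu(U_w^-)\le\sum_w\nu\big(R\cap B(w,12\rho)\big).$$
The overlap of these balls is bounded in terms of $d$ alone. The lemma now follows from (8). ∎

*Proof of Theorem B.* Let $\nu$ be a $(\theta,H,\beta)$-smooth measure of $Y$. Put
$$D=\{y:\log|DY_n(y)|_*>S_n\varphi(y)+5\delta n\}.$$
If $Y_{T+\tau}x\in D$, then at least one of the following holds:

- $x\in G$;
- $Y_Tx\notin K_\theta(Y)$;
- $Y_Tx$ belongs to the set in Lemma 2.5.

By Definition 1.3 and Lemma 2.4, the first alternative has measure at most $\beta+CH\rho^{1/3}$. The second has measure at most $\beta$. By invariance and Lemma 2.5,
$$\nu(D)\le(C_0+2)\beta+o(1)$$
as $\rho\to0$, uniformly in $\nu$.

Let
$$A_*=1+\|\varphi\|_\infty+\sup\{\log|DY'_1(x)|_*:\ x\in M,\ \|Y'-X\|_{C^1}<1\}.$$
By (1),
$$\chi_Y^+(\nu)\le\frac1n\int\log|DY_n|_*\,d\nu\le\int\varphi\,d\nu+5\delta+A_*\nu(D).$$
Taking $\rho$ small proves the theorem with $C_*=A_*(C_0+2)$. This constant depends only on $d$, $X$ and $\varphi$. ∎

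## 3. Proof of Theorem A

We first check that generalized $u$-Gibbs states are smooth in the sense of Definition 1.3.

**Lemma 3.1.** *Let $\mu$ be a generalized $u$-Gibbs state of $X$, and let $\beta\in(0,1)$. There are a type $\theta$ with $N>\|X\|_{C^3}$ and an integer $H$ such that $\mu$ is $(\theta,H,\beta)$-smooth.*

*Proof.* Suppose that the conditional measures on $W^i$ are absolutely continuous. Then $\mu$ has no atoms, so by ergodicity it gives no mass to the singularities. In particular, zero is an exponent and $\chi_{i+1}\ge0$.

Put $k=\dim W^i$. Choose rationals $a,b$ with $\chi_{i+1}<a<b<\chi_i$, and then an admissible $\varepsilon$. By Oseledets' theorem, $K=K_\theta(X)$ has measure greater than $1-\beta/2$ when $N$ is large. For almost every $x\in K$, the disc $W'(x)$ is a neighborhood of $x$ in $W^i(x)$.

Let $\pi$ be the normalized restriction of $\mu$ to $K$, and put $m=\int\mathrm{Leb}_{W'(x)}\,d\pi(x)$. Take $A\subset K$ with $\mu(A)>0$. For almost every $x\in A$, the conditional measure at $x$ gives positive mass to $A\cap W'(x)$. Hence $\mathrm{Leb}_{W'(x)}(A)>0$ for these $x$, and so $m(A)>0$.

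Thus $\mu|_K=\varrho\,m$ for some density $\varrho$. For large $H$, the measure $\nu'=\min(\varrho,H)\,m$ has mass at least $1-\beta$, as required. ∎

The next lemma says that, at a generic flow, smooth measures persist without losing expansion.

**Lemma 3.2.** *There is a residual set $\mathcal R\subset\mathfrak X^\infty(M)$ with the following property. Let $X\in\mathcal R$, and let $\mu$ be a $(\theta,H,\beta)$-smooth measure of $X$, with $H,\beta$ rational. Let $\varphi$ be continuous and let $\delta>0$. Then every $Y$ close enough to $X$ has a $(\theta,H,\beta)$-smooth measure $\nu$ such that*
$$\int\varphi\,d\nu<\int\varphi\,d\mu+\delta,\qquad \chi^+_Y(\nu)>\chi_X^+(\mu)-\delta .$$

*Proof.* On the open set $\{\|Y\|_{C^3}<N\}$, define
$$\mathcal K(Y)=\{(\nu,s):\ \nu\text{ is }(\theta,H,\beta)\text{-smooth for }Y,\ \ 0\le s\le\chi_Y^+(\nu)\}.$$
These sets may be empty, and they lie in a fixed compact metric space.

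The graph of $\mathcal K$ is closed. To see this, take a convergent sequence in the graph and pass to limits of the associated measures $\nu'$ and $\pi$. By Lemma 2.2(a), the limits are carried by the limit block and satisfy the inequalities of Definition 1.3. The inequality for $s$ passes to the limit by (1).

So $\mathcal K$ is upper semicontinuous. By Fort's theorem [F], its discontinuity points form a meager set. Remove these sets for the countably many choices of $(\theta,H,\beta)$, and call what remains $\mathcal R$.

For $X\in\mathcal R$, the point $(\mu,\chi^+_X(\mu))\in\mathcal K(X)$ is approximated by points of $\mathcal K(Y)$ as $Y\to X$. This is the assertion. ∎

*Proof of Theorem A.* Let $X\in\mathcal R$, let $\mu$ be a generalized $u$-Gibbs state, and let $\delta>0$.

Since $X_1$ is $C^\infty$, its entropy is upper semicontinuous on invariant measures, by Newhouse [N]. By [W, Theorem 9.12], there is then a continuous function $\varphi$ such that
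$$h_X(m)\le\int\varphi\,dm\quad\text{for every $X_1$-invariant }m,\qquad \int\varphi\,d\mu<h_X(\mu)+\delta .$$

Let $C_*$ be the constant of Theorem B, and choose a rational $\beta\in(0,1)$ with $C_*\beta<\delta$. Lemma 3.1 gives $\theta$ and $H$ such that $\mu$ is $(\theta,H,\beta)$-smooth. Lemma 3.2 then gives a neighborhood of $X$, and Theorem B gives a field $Y$ in this neighborhood.

For the measure $\nu$ of $Y$ provided by Lemma 3.2, we obtain
$$\chi_X^+(\mu)-\delta<\chi_Y^+(\nu)\le\int\varphi\,d\nu+7\delta<h_X(\mu)+9\delta .$$
As $\delta$ is arbitrary, $\chi_X^+(\mu)\le h_X(\mu)$. Ruelle's inequality gives equality, so $\mu$ is SRB by [LY]. This proves the theorem for flows.

Now let $f$ be a diffeomorphism of $M$. Take a small open neighborhood $\mathcal O$ of its suspension field, in the space of $C^\infty$ fields on the mapping torus. The map sending a field to its first return map on $M$ is continuous and open on $\mathcal O$. It therefore sends $\mathcal R\cap\mathcal O$ to a residual subset of a neighborhood of $f$.

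Under this correspondence, generalized $u$-Gibbs states of the return map suspend to generalized $u$-Gibbs states of the flow. By Abramov's formula, the equality $h=\chi^+$ holds for one measure if and only if it holds for the other. So the conclusion is locally residual in $\mathrm{Diff}^\infty(M)$, and hence residual. ∎

*Proof of Corollary 1.1.* We use the following facts for smooth diffeomorphisms [PS], [BDV, Section 11.2]:

- Gibbs $u$-states exist on $A$, and their ergodic components are Gibbs $u$-states.
- For Lebesgue almost every point in the basin, every accumulation point of the time averages is a Gibbs $u$-state.
- The same holds for Lebesgue almost every point in any strong unstable leaf.

For flows, apply these facts to $X_1$ and average over $t\in[0,1]$.

Let $\mu$ be an ergodic Gibbs $u$-state. By domination, $E^{uu}$ is almost everywhere the sum of the Oseledets spaces with exponents at least $\chi_i$, for some $\chi_i>0$. Its leaves are the manifolds $W^i$. So $\mu$ is a generalized $u$-Gibbs state, and it is SRB by Theorem A. All the assertions follow. ∎

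*Proof of Corollary 1.2.* A transitive hyperbolic attractor has exactly one SRB measure, and this measure has full support [Bo], [BR]. By Corollary 1.1, it is the only Gibbs $u$-state. By the third fact above, it is the limit of the time averages of Lebesgue almost every point in every strong unstable leaf. ∎
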